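# An efficient approximation scheme for optimal multi-item auctions with independent values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an efficient polynomial-time approximation scheme for revenue-optimal Bayesian auctions with additive bidders and independent item values. The numbers of bidders and items are arbitrary, and the value distributions need not be identical or regular. The running time is polynomial in the description of the marginal distributions, although each bidder has exponentially many types. The auction is exactly Bayesian incentive compatible.

## 1. Introduction

A seller has $m$ items and faces $n$ additive, quasi-linear bidders. The values $v_{ij}\ge0$ are mutually independent. Each has finite support, and the input lists its rational values and probabilities. Let $|I|$ be the input length. Let OPT be the largest expected revenue of any randomized auction that is Bayesian incentive compatible (BIC) and interim individually rational (IR).

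**Theorem 1.** There are a computable function $f$ and a randomized algorithm with the following property. Given an instance, $\varepsilon>0$ and an integer $k$, the algorithm runs in expected time $f(\varepsilon)(|I|+k)^{O(1)}$. With probability at least $1-2^{-k}$, it outputs an auction that is exactly BIC, is ex post IR, and has expected revenue at least $(1-\varepsilon)\mathrm{OPT}$. The auction can be executed within the same expected time bound.

### Previous results

* Alaei, Fu, Haghpanah, Hartline and Malekian [1] and Cai, Daskalakis and Weinberg [2] compute optimal auctions in time polynomial in the number of *types*, which here is exponential in $m$. The conclusion of [1] singles out succinctly described type spaces, noting that no single-agent algorithm was available for them.
* Exact optimization is #P-hard for one buyer with two-point values [3], and also for one buyer with i.i.d. values [4].
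* For general distributions, polynomial-time guarantees were constant factors. For one buyer, [5] gives a factor 6, building on [6, 7]; the constant has since been improved (see [8]). For many bidders, Yao [9] gave a constant factor, and Cai, Devanur and Weinberg [10] gave a factor 8.
* Approximation schemes were known under symmetry or hazard-rate assumptions [11, 12]. Building on [13], Kothari, Mohan, Schvartzman, Singla and Weinberg [14] gave quasi-polynomial schemes for one additive buyer whose values are i.i.d. or have constant support size, and for one unit-demand buyer.

Open Questions 1 and 2 of [14] ask whether even a *subexponential* scheme exists for one additive buyer, and for several. To my knowledge both were open. Theorem 1 answers the additive case of both in polynomial time, with an exponent independent of $\varepsilon$.

The function $f$ has tower-type growth, so the algorithm is not practical. We do not treat unit-demand bidders or dominant-strategy implementation with several bidders.

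### Outline

Section 3 contains the main new idea. For one buyer with bounded values and convex production costs, any mechanism can be compressed into a constant number of "plans". We group the items and plant one marked item in each group. The planting is statistically almost invisible, and it lets us average the incentive constraints.

Section 4 removes the bound on values. Section 5 reduces many bidders to one, in the spirit of [1]: multipliers on Border's constraints become production costs, where the seller may choose among several cost functions for each item. Notation introduced within each of these sections is local to it.

## 2. Preliminaries

An algorithm is *efficient* if it runs in time $f\cdot(\text{input length})^{O(1)}$, where $f$ is a computable function of its accuracy parameters. Constants in $O(\cdot)$ are absolute.

A *menu* is a compact set of options $(x,p)\in[0,1]^m\times\mathbb R$ containing $(0,0)$, with a rule choosing for every $v\in\mathbb R_+^m$ an option $(x(v),p(v))$ that maximizes $v\cdot x-p$. Every truthful IR single-buyer mechanism on a finite type space extends to a finite menu. The utility $u(v)=v\cdot x(v)-p(v)\ge0$ satisfies
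$$u(v')\ge u(v)+(v'-v)\cdot x(v).\tag{1}$$
Hence $x_j$ is nondecreasing in $v_j$, and $u(t,v_{-j})=u(0,v_{-j})+\int_0^t x_j(s,v_{-j})\,ds$. Every menu that our algorithms output has nonnegative prices and an efficiently computable choice rule.

We use two elementary facts. A sum of independent $[0,1]$-valued variables with total mean $\mu$ has $L^2$ norm at most $\mu+1$. Also, by coupling and Cauchy–Schwarz,
$$|E_P\phi-E_{P'}\phi|\le\big(\|\phi\|_{L^2(P)}+\|\phi\|_{L^2(P')}\big)\sqrt{d_{TV}(P,P')}.\tag{2}$$

## 3. One buyer with bounded items

A *bounded item* consists of a finitely supported value distribution on $[0,1]$ and a cost function $c_j$ on $[0,1]$. The cost is piecewise linear, convex, nondecreasing and 1-Lipschitz, with $c_j(0)=0$. Values of different items are independent. The *profit* of an option is $p-\sum_jc_j(x_j)$. Define the surplus and the *weight* by
$$s_j(v;z)=\max_{0\le x\le z}\big(vx-c_j(x)\big),\qquad s_j(v)=s_j(v;1),\qquad \lambda_j=E\,s_j(v_j).$$

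For each $j$ we are given a list of bounded items, called *versions*, each with a rational *charge* of either sign. A *selection* picks one version for each $j$. A *benchmark* is a selection of total weight $\lambda^*\le1$, together with a finite menu whose options all have price at most 1 and nonnegative profit.

**Proposition 2.** Given $\eta>0$, an efficient deterministic algorithm lists pairs (selection, menu) such that, for every benchmark, some listed pair has these properties:

1. Its total charge is at most that of the benchmark.
2. Its expected profit is at least that of the benchmark minus $\eta$.
3. All its options have nonnegative profit, and it sells only items from a set of total weight at most $\lambda^*+\eta$. The buyer's choice depends only on the values of those items.

It suffices to prove this with errors $O(\sqrt\eta)$, where $1/\sqrt\eta\ge2$ is an integer.

### 3.1 Classes, layouts and plans

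Write $v_j=v_j(q_j)$, where the *quantile* $q_j$ is uniform on $(0,1]$ and $v_j(\cdot)$ is nonincreasing. Monotonicity gives
$$s_j(v_j(q))\le\lambda_j/q.\tag{3}$$

For an integer $L\ge2$ put
$$\alpha=\eta^2/L^3,\qquad A=\{0,\alpha,2\alpha,\dots,1\},\qquad w=\alpha/(L\Gamma),\qquad L'=w^{-6}.$$
Here $\Gamma\ge2$ is an integer, depending only on $\alpha$, that bounds the number of classes defined below. The *level* of a number is that number rounded down to $A$.

An item is *heavy* if $\lambda_j\ge1/L$, and *light* if $0<\lambda_j\le1/L'$. A heavy item is always *special*. A light item is

* *special* if $q_j\le L\lambda_j$;
* in the *window* if $L\lambda_j<q_j\le L'\lambda_j$;
* in the *core* otherwise.

For a light item define
$$\tau_j=v_j(L\lambda_j),\qquad \Delta_j=\tau_j-v_j(L'\lambda_j),$$
$$\gamma_j(z)=\frac{E[s_j(v_j;z)\mathbf 1_{\rm core}]}{\lambda_j},\qquad
\kappa_j=\frac{E[\min\{s_j(v_j),s_j(\tau_j)\}\mathbf 1_{\rm not\ core}]}{\lambda_j}.$$
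These quantities lie in $[0,1]$, and $\gamma_j$ is concave and nondecreasing. For a heavy or light item, let $\sigma_j$ be the law of the level of $v_j$, given that $j$ is special.

The *class* of a heavy or light item records:

* whether it is heavy or light;
* the levels of $c_j(z)$ for $z\in A$;
* the support of $\sigma_j$, and its probabilities rounded down to multiples of $\alpha^2$;
* if it is heavy, the level of $\lambda_j$;
* if it is light, the levels of $\tau_j$, $\kappa_j$ and $\gamma_j(z)$ for $z\in A$.

Within a class, the laws $\sigma_j$ differ by at most $\alpha$ in total variation. Costs differ by at most $\alpha$ on $A$, and by at most $2\alpha$ everywhere.

A *layout* is a family of disjoint *groups* of items, each contained in one class. It has at most $L$ heavy groups, each a single item. It has at most $1/w$ light groups, each of total weight in $[(1-\alpha)w,(1+\alpha)w]$. Thus it has $N\le2/w$ groups. Its *shape* is the list of their classes.

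A *plan* consists of a set of *active* groups containing all heavy groups, a vector $z\in A^N$, and a nonnegative fee. A buyer who takes the plan pays the fee, and then buys as follows.

* In each active group $g$, she must name one item $j$ and buy quantity $z_g$ of it at cost $c_j(z_g)$.
* In each inactive group $g$, she may buy any quantity up to $z_g$ of every item, at cost.

Items outside the layout are not sold. The seller's profit is the fee. A finite set of plans, together with $(0,0)$, forms a menu whose best option is easy to compute.

### 3.2 Choosing the scale

Fix a benchmark, with allocation $x$, utility $u$ and expected profit $P^*\le1$. Let $L_1=2$ and $L_{k+1}=(L_k)'$.

**Lemma 3.** For some $k\le6/\eta$, the following three quantities are all at most $\eta$ at scale $L=L_k$:
$$\sum_{j:\,1/L'<\lambda_j<1/L}\lambda_j,\qquad \sum_{j\text{ light}}\lambda_j\kappa_j,\qquad E\sum_{j\text{ light and special}}\Delta_jx_j.$$

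*Proof.* Sum each quantity over $k$. The first sums to at most 1.

For the second, $\lambda_j\kappa_j$ is the integral of $s_j(v_j(q))$ over the window, plus
$$L\lambda_js_j(\tau_j)\le2\int_{L\lambda_j/2}^{L\lambda_j}s_j(v_j(q))\,dq.$$
The windows are disjoint for different $k$, and so are these intervals of integration. The total is therefore at most 3.

For the third, fix $q$ and $j$. Over the scales at which $j$ is light and special, the $\Delta_j$ telescope to at most $v_j$. The total is at most $E\sum_jv_jx_j\le\lambda^*+E\sum_jc_j(x_j)\le2$.

The three totals add to at most 6, so some $k\le6/\eta$ works. ∎

Fix this scale. Make each heavy item a group. Pack each light class greedily into groups of weight $w_g\in[w,w+1/L']$, leaving less than $w$ over. This is the *benchmark layout*. The items outside it have total weight at most $\eta+\Gamma w=O(\eta)$.

Choose a representative item in each group $g$, and write $c_g,\sigma_g,\gamma_g$ for its data. For a light group, let $t_g$ be the common level of its thresholds $\tau_j$, and put $\mu_g=Lw_g$.

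### 3.3 Planting marked items

A *state* $a$ gives each group $g$ a level $a_g\in\operatorname{supp}\sigma_g$ or, only if $g$ is light, the symbol $\bot$. Group $g$ is *active* in $a$ if $a_g\ne\bot$. Let $|a|$ count the active groups. Put $\hat a_g=a_g$ for active groups, and $\hat a_g=t_g$ otherwise.

A *random state* has independent coordinates. A heavy group draws from $\sigma_g$. A light group draws from $\sigma_g$ with probability $\mu_g$, and is $\bot$ otherwise. Thus $E|a|\le L$.

We construct quantile vectors $q^a$ for all states $a$ on one probability space.

1. Give each item outside the layout a uniform quantile. Give each light item in the layout a *background* quantile, uniform on $(L\lambda_j,1]$.
2. In each group, mark one item $J_g$, chosen with probability proportional to weight.
3. For each possible value of $a_g$, draw a replacement quantile for $J_g$. For a level, it is uniform among the special quantiles of $J_g$ with that level. For $\bot$, it is uniform on the window of $J_g$.

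The vector $q^a$ gives each $J_g$ the replacement indexed by $a_g$. So $q^a$ and $q^b$ differ only at the marked items of groups with $a_g\ne b_g$.

Let $P$ be the true, uniform law of $q$. Let $P^\circ$ be the law of $q^a$ for an independent random state $a$. Both are products over the groups and the outside items.

**Lemma 4.** The total variation distances between the group marginals of $P$ and $P^\circ$ sum to $O(L\alpha)$.

*Proof.* Heavy groups have identical marginals. For a light group, let $\nu$ be its background law, and let $\nu_j$ be $\nu$ with $q_j$ replaced by a uniform special quantile.

Both the true law and the mixture $(1-\mu_g)\nu+\sum_jL\lambda_j\nu_j$ dominate the measure $(1-\mu_g)(\nu+\sum_jL\lambda_j\nu_j)$. This measure has mass $1-\mu_g^2$, so the two laws are within $\mu_g^2$. Replacing each $\sigma_j$ by $\sigma_g$ adds at most $\mu_g\alpha$.

It remains to plant a window quantile in $\nu$. Let $\omega_j\ge(L'-L)\lambda_j$ be the $\nu$-probability that $j$ is in its window. The planted law has density
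$$\sum_{j\in g}\frac{\lambda_j}{w_g}\cdot\frac{\mathbf 1[j\text{ in window}]}{\omega_j}$$
with respect to $\nu$. This density has mean 1 and, by independence, variance at most $1/(w_g(L'-L))\le2w^5$. So planting adds at most $w^2$.

Finally, $\sum_g(\mu_g^2+\mu_g\alpha+w^2)=O(L\alpha)$. ∎

Let $\Xi(q)$ be the number of special items in the layout plus $\sum_js_j(v_j)$. Its $L^2$ norm under $P$ is $O(L)$. The same holds under $P^\circ$. Indeed, $\Xi(q^a)$ is at most $2|a|$, plus the surplus at the quantiles of step 1, plus the surplus at the window replacements. The last two are sums of independent $[0,1]$-valued variables, with means at most $1$ and $1/(w(L'-L))\le1$.

Since $L\sqrt{L\alpha}=\eta$, inequality (2) gives
$$|E_P\phi-E_{P^\circ}\phi|=O(\eta)\quad\text{whenever }|\phi|\le\Xi.\tag{4}$$

### 3.4 Averaging the benchmark

We regard $x$ and $u$ as functions of quantiles. For each fixed state $a$, define
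$$U_a=E\,u(q^a),\qquad \bar z_{ag}=E\,x_{J_g}(q^a),\qquad d_a=E\sum_{g\text{ light, active in }a}\Delta_{J_g}x_{J_g}(q^a).$$
Let $z_{ag}$ be $\min\{1,\bar z_{ag}+\alpha\}$ rounded up to $A$, so $0\le z_{ag}-\bar z_{ag}\le2\alpha$. Put
$$V_a=\sum_{g\text{ active}}\big(a_gz_{ag}-c_g(z_{ag})\big)+\sum_{g\text{ inactive}}w\,\gamma_g(z_{ag}).$$

**Lemma 5.** For all states $a,b$,
$$U_a\ge U_b+\sum_g(\hat a_g-\hat b_g)z_{bg}-d_b-3\alpha(|a|+|b|).\tag{5}$$
For a random state $a$, we have $E\,d_a=O(\eta)$ and $P^*\le E[V_a-U_a]+O(\eta)$.

*Proof.* Apply (1) to $q^a$ and $q^b$. If $a_g\ne b_g$, the value of $J_g$ in $q^b$ is at most $\hat b_g+\alpha$. Its value in $q^a$ is at least $\hat a_g-\Delta_{J_g}\mathbf 1[a_g=\bot]$. There are at most $|a|+|b|$ such groups, and those with $a_g=\bot$ are active in $b$. Taking expectations and replacing $\bar z$ by $z$ proves (5).

The bound on $E\,d_a$ follows from Lemma 3 and (4).

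For the last claim, write
$$P^*=E_P\sum_j\big(v_jx_j-c_j(x_j)\big)-E_Pu.$$
Profits are nonnegative, so $0\le u\le\sum_js_j(v_j)$. By (4), $E_Pu\ge E\,U_a-O(\eta)$. In the sum, items outside the layout and items in their windows contribute $O(\eta)$, by Lemma 3. Two contributions remain.

*Special items.* By (4) we may pass to $P^\circ$, where the special items are the marked items of the active groups. Given $a$, Jensen's inequality bounds the contribution of an active group by
$$(a_g+\alpha)\bar z_{ag}-c_g(\bar z_{ag})+2\alpha\le a_gz_{ag}-c_g(z_{ag})+5\alpha.$$

*Core items.* Fix a light item $j$, the other quantiles $q_{-j}$, and any window quantile $q_j'$. By monotonicity, every core quantile of $j$ receives allocation at most $x_j(q_j',q_{-j})$. So the core contribution of $j$, given $q_{-j}$, is at most $\lambda_j\gamma_j(x_j(q_j',q_{-j}))$.

Group $g$ therefore contributes at most $w_gE\,\gamma_J(x_J(\tilde q))$. Here $J\in g$ is chosen proportionally to weight, and $\tilde q$ is drawn from $P$ with coordinate $J$ then resampled in its window.

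With probability at least $1-\mu_g$, group $g$ had no special item before resampling. Given this event, $(J,\tilde q|_g)$ has the law of $(J_g,q^a|_g)$ given $a_g=\bot$. Applying Lemma 4 to the other groups, we can couple so that $(J,\tilde q)=(J_g,q^a)$ and $a_g=\bot$, except with probability $\mu_g+O(L\alpha)=O(L\alpha)$.

For $j\in g$ and any $y\in[0,1]$, rounding $y$ up to $A$ shows that $\gamma_j(y)\le\gamma_g(\min\{1,y+\alpha\})+\alpha$. The right side is concave in $y$. By Jensen's inequality, the core of $g$ contributes at most
$$w\,E\big[\mathbf 1[a_g=\bot]\,\gamma_g(z_{ag})\big]+O(wL\alpha).$$
Summing over the groups finishes the proof. ∎

### 3.5 Transfer to any layout of the same shape

**Lemma 6.** Take any selection and any layout for it with the shape of the benchmark layout. Some menu of plans earns expected profit at least $P^*-O(\sqrt\eta)$, however ties are broken. Its fees are multiples of $(1-\sqrt\eta)\eta$ in $[0,3N+2]$.

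*Proof.* Identify the groups of the two layouts. In this proof, items $j$ belong to the new layout, while $c_g,\gamma_g,t_g$ keep their meanings.

For each state $b$, let plan $b$ have the active groups of $b$ and the vector $z_b$. Let $Y_b(q)$ be the buyer's utility from it before the fee. Let $\Pi_b$ be
$$V_b-U_b+d_b+5\alpha|b|$$
rounded up to a multiple of $\eta$. Then $\Pi_b\le3|b|+2$.

Define
$$Z(q)=\sum_{j\text{ light, not core}}\min\{s_j(v_j),s_j(\tau_j)\}+\sum_{g\text{ light}}\max_{z\in A}\Big|\sum_{j\in g\text{ in core}}s_j(v_j;z)-w\gamma_g(z)\Big|.$$
The first sum has mean $O(\eta)$, by Lemma 3 and because classes record $\kappa_j$. Each inner sum in the second term has mean $w\gamma_g(z)\pm O(\alpha w)$. By (3), its variance is at most $2w/L'=2w^7$. Hence
$$EZ\le O(\eta)+w^{-1}\big(O(\alpha w)+|A|\sqrt{2w^7}\big)=O(\eta).$$

Call $q$ *regular* if no group has two special items. A regular $q$ defines a state $a$, by recording in each group the level of the special item, or $\bot$ if there is none. We claim that for every $b$,
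$$Y_b(q)\le V_b+\sum_g(\hat a_g-\hat b_g)z_{bg}+2\alpha(|a|+|b|)+Z,\tag{6}$$
$$Y_a(q)\ge V_a-\alpha|a|-Z.\tag{7}$$

For (6), every value in group $g$ is at most $\hat a_g+\alpha$. So a group active in $b$ yields at most $\hat a_gz_{bg}-c_g(z_{bg})+2\alpha$. In a group inactive in $b$, a special item $j$ yields at most
$$s_j(\tau_j)+(v_j-\tau_j)z_{bg}\le s_j(\tau_j)+(\hat a_g-\hat b_g)z_{bg}+\alpha.$$
The term $s_j(\tau_j)$, the window items and the deviation of the core are all counted in $Z$. For (7), the buyer names her special items in the active groups and buys optimally from the core elsewhere.

Combining these with (5) gives
$$Y_b-\Pi_b\le U_a+5\alpha|a|+Z,\qquad Y_a-\Pi_a\ge U_a-d_a-6\alpha|a|-Z-\eta.$$
Since $U_a\ge0$, the first bound also holds for the null option, with $Y=\Pi=0$. So at fees $\Pi$, no alternative beats plan $a$ by more than
$$e=d_a+11\alpha|a|+2Z+\eta.$$

We now use the standard discounting trick, usually credited to Nisan (see [14]). Put $\theta=\sqrt\eta$, and offer each plan with $\Pi_b\ge0$ at fee $(1-\theta)\Pi_b$. If plan $a$ is offered and the buyer chooses $b$, then
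$$\theta(\Pi_a-\Pi_b)\le(Y_b-\Pi_b)-(Y_a-\Pi_a)\le e.$$
Profit is always nonnegative. Hence, whether or not plan $a$ is offered, the profit at a regular $q$ is at least $(1-\theta)(\Pi_a^+-e/\theta)$.

Compare the law of the state, with an extra symbol for irregular $q$, to the law of a random state. A heavy group contributes at most $\alpha$ to their distance. A light group contributes $O((Lw)^2+Lw\alpha)$, as in the first part of the proof of Lemma 4. The total is $O(L\alpha)$.

The functions $\Pi_a^+$, $d_a$ and $|a|$, set to zero on the extra symbol, are $O(|a|+1)$. They have $L^2$ norm $O(L)$ under both laws, so by (2) their expectations change by $O(\eta)$. By Lemma 5, the expected profit is at least
$$(1-\theta)\big(P^*-O(\eta)-O(\eta)/\theta\big)\ge P^*-O(\sqrt\eta).\qquad∎$$

### 3.6 The algorithm

Try every scale $L_k$ with $k\le6/\eta$, and every shape. For each, solve a linear program that fractionally assigns every $j$ to a pair (version, destination). The destination is either a group of that version's class or "unused". Each heavy group must receive total assignment 1. Each light group must receive total weight in $[w,w+1/L']$. The objective is to minimize total charge.

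For the right scale and shape, the benchmark layout is feasible. An optimal vertex has at most $m+N$ positive variables, so at most $N$ indices $j$ are split. Keep the other indices fixed and drop the light constraints. The remaining constraints form a bipartite assignment system, so the split indices can be assigned integrally without increasing the charge.

Each light weight changes by at most $N/L'$, and $(N+1)/L'\le\alpha w$. We obtain a layout of the required shape. Its weight is at most $\lambda^*+O(L\alpha)$.

For this layout, list all sets of plans with fees as in Lemma 6. Their number depends only on $\eta$. Lemma 6 now proves Proposition 2. ∎

## 4. One buyer with arbitrary values

Fix $\varepsilon\le1/4$ and a positive integer $Q$. A *tariff* is a pair $(F,c)$, where $F\ge0$ and $c$ is convex and nondecreasing on $[0,1]$, has $c(0)=0$, and is linear between consecutive multiples of $1/Q$. Each item has a list of tariffs, including one with $F=0$. For a menu $M$ define
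$$\mathrm{Rev}(M)=E\,p(v),\qquad \mathrm{Cost}(M)=\sum_j\min_{(F,c)\text{ listed for }j}\big(F+E\,c(x_j(v))\big).$$

**Proposition 7.** Suppose we are given independent finitely supported values, the tariff lists, and a rational $\delta>0$. An efficient deterministic algorithm, with accuracy parameters $\varepsilon$ and $Q$, lists menus of which one satisfies
$$\mathrm{Rev}(M)-\mathrm{Cost}(M)\ge\max_{M'}\big[(1-2\varepsilon)\mathrm{Rev}(M')-\mathrm{Cost}(M')\big]-\delta.$$

The proof adapts the core–tail method of [5, 7, 10] and the treatment of very high values in [13, 14].

### Step 1: Normalization

Fix tariffs $(F_j,c_j)$ and a finite menu attaining the maximum. They exist because, for fixed tariffs, the problem is a linear program. Keep only $(0,0)$ and the options chosen with positive probability. Every option satisfies $(1-2\varepsilon)p\ge\sum_jc_j(x_j)$, since deleting those that do not would improve the objective.

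Let $R$ be the revenue and $K$ the cost. The maximum is nonnegative, so $K\le(1-2\varepsilon)R$. If $R\le\delta$, the null menu suffices. Otherwise we try all powers of two between $\delta$ and $2\sum_jEv_j$ as the unit of money, and may assume $1/2<R\le1$.

For any tariff, write $\tilde c=c/(1-\varepsilon)$. For the fixed menu, put $\pi=p-\sum_j\tilde c_j(x_j)\ge0$. It suffices to list a menu with
$$\mathrm{Rev}-\mathrm{Cost}\ge E\pi-\sum_jF_j-\varepsilon/2,\tag{8}$$
because the right side is at least $R-K/(1-\varepsilon)-\varepsilon R\ge(1-2\varepsilon)R-K$.

### Step 2: An easy case

For any tariff of item $j$, let $\beta_j$ be the initial slope of $\tilde c_j$, and put
$$\xi_j=v_j\mathbf 1[v_j>\beta_j],\qquad r_j=\max_t\,t\Pr[\xi_j\ge t],\qquad h_j=r_j+E\min\{\xi_j,1\}.$$
Let $h=\sum_jh_j$ and $C=16Q/\varepsilon$. The right to buy quantity $1/Q$ of item $j$ at cost $c_j(1/Q)$ is worth at least $\varepsilon\xi_j/Q$. There are two simple ways to sell these rights.

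* Selling them separately earns at least $\varepsilon\sum_jr_j/Q$.
* Let $D=\sum_jE\min\{\xi_j,1\}$. If $D\ge8$, selling them together for $\varepsilon D/(2Q)$ earns at least $\varepsilon D/(4Q)$, by Chebyshev's inequality.

So if $h\ge16$, one of these menus earns at least $2h/C$ above its variable cost.

List both menus for the tariffs that maximize $2h_j/C-F_j$ item by item. Suppose the tariffs of Step 1 have $h\ge C$. Since they also have $\sum_jF_j\le1$, the maximizing tariffs satisfy $2h/C-\sum_jF_j\ge1$, and in particular $h\ge16$. One listed menu then has $\mathrm{Rev}-\mathrm{Cost}\ge1\ge R$, and we are done.

We may therefore assume that the tariffs of Step 1 have $h\le C$.

### Step 3: Separating the tail

Take $\eta$ to be a sufficiently small constant times $\varepsilon/C$, with $1/\eta$ an integer. Let $B_0$ be a large integer depending on $\varepsilon$ and $Q$. Below, $o(1)$ denotes terms that vanish as $B_0\to\infty$, uniformly over instances.

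Among the first $1/\eta$ numbers $B_0,B_0^3,B_0^9,\dots$, some $B$ satisfies $E[p\,\mathbf 1[B<p\le B^3]]\le\eta$. The algorithm tries them all. Put $H=B^2$ and $W=\lceil C(1+\ln H)\rceil$. Then
$$\sum_j\Pr[\xi_j\ge t]\le C/t,\qquad \sum_jE\min\{\xi_j,H\}\le W.\tag{9}$$

Let $\mathcal E$ be the event $\max_j\xi_j>H$, and let $P_0=E[\pi\,\mathbf 1[\mathcal E^c,\ p\le B]]\le1$.

Call $j$ *cheap* if $\beta_j\le H$. For cheap $j$, let $X_j$ be the largest $x_j$ among options of price at most $B$. For other items put $X_j=0$. For any tariff of item $j$, define
$$\rho_j(y)=\max_t\,(t-\tilde c_j'(y))^+\Pr[v_j\ge t]\le r_j,\qquad T_j(X)=\int_X^1\rho_j(y)\,dy.$$
We claim that
$$E\pi\le P_0+\sum_jT_j(X_j)+\eta+o(1).\tag{10}$$

On $\mathcal E^c$, individual rationality gives $\pi\le\sum_j\min\{\xi_j,H\}$. This sum has second moment at most $W^2+HW$, and $\Pr[p>B^3]\le B^{-3}$. By Cauchy–Schwarz, $\mathcal E^c$ contributes at most $P_0+\eta+o(1)$.

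On $\mathcal E$, let $j$ be the first index maximizing $\xi_j$. Then
$$\pi\le\big(v_jx_j-u(v)-\tilde c_j(x_j)\big)+\sum_{k\ne j}\xi_k.$$
By independence and (9), the last sum contributes at most
$$\sum_kE\Big[\xi_k\frac{C}{\max\{\xi_k,H\}}\Big]\le \frac{CW}{H}=o(1).$$

For the first term, fix $v_{-j}$ and let $t(y)=\inf\{t\ge0:x_j(t,v_{-j})\ge y\}$. The integral formula for $u$ gives
$$v_jx_j-u(v)=\int_0^{x_j}t(y)\,dy-u(0,v_{-j}).$$
For $X=\min\{X_j,x_j\}$, it also gives
$$\int_0^Xt(y)\,dy-u(0,v_{-j})=t(X)X-u(t(X),v_{-j})\le B.$$
The inequality holds because an option with allocation at least $X$ is available at price at most $B$. Since $t(y)\le v_j$ for $y\le x_j$,
$$v_jx_j-u(v)-\tilde c_j(x_j)\le B+\int_{X_j}^1\big(t(y)-\tilde c_j'(y)\big)^+\mathbf 1[v_j\ge t(y)]\,dy.$$
The integral is nonnegative. Its expectation is at most $T_j(X_j)$, since $t(\cdot)$ does not depend on $v_j$. Finally, $B\Pr[\mathcal E]\le BC/H=o(1)$. This proves (10).

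### Step 4: The bounded instance

A version of item $j$ is specified by a tariff and a capacity $X\in[0,1]$. We require that $X$ be a multiple of $\eta/(2Q)$, and that $\tilde c$ be $H$-Lipschitz on $[0,X]$. The version has

* value $Xv_j\mathbf 1[v_j\le H]/H$;
* cost $x\mapsto\tilde c(Xx)/H$;
* charge $F-T_j(X)+(W+1)\Pr[v_j>H]\,\mathbf 1[X>0]$.

Thus quantities are measured in units of $X$, and values and costs in units of $H$.

We construct a benchmark. Use the tariffs of Step 1, and let the capacity $\hat X_j$ be $(1-\eta)X_j$ rounded up to the grid. This is a valid version:

* If $X_j=0$, then $\hat X_j=0$.
* If $0<X_j<1/Q$, then $\hat X_j\le1/Q$, and the slope is $\beta_j\le H$.
* If $X_j\ge1/Q$, then $\hat X_j\le X_j-\eta/(2Q)$. Since $\tilde c_j(X_j)\le B$, convexity bounds the slope by $2QB/\eta\le H$.

By (9), this selection has weight at most $W/H\le1$. Only cheap items have positive capacity, and for them $v_j>H$ implies $\xi_j>H$. Using $\rho_j\le r_j$ and (9), the total charge is at most
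$$\sum_jF_j-\sum_jT_j(X_j)+C\eta+o(1).\tag{11}$$

For the benchmark menu, keep only the options of price at most $B$, and break ties in favor of profit. Against the values $v_j^\circ=v_j\mathbf 1[\xi_j\le H]$, this menu earns profit at least $P_0$ under the costs $\tilde c_j$. For cheap items, $v_j^\circ=v_j\mathbf 1[v_j\le H]$. For the others, $v_j^\circ\le\beta_j$.

Fix the values of the non-cheap items at a realization maximizing conditional expected profit. Remove those items from every option, and subtract their value from its price. Utilities are unchanged, and no option loses profit.

Finally, multiply all allocations and prices by $1-\eta$. The buyer's preferences are unchanged, the allocations fit the capacities, and convexity leaves expected profit at least $(1-\eta)P_0$. After the change of units, this is a benchmark.

### Step 5: Returning to the real buyer

Apply Proposition 2 with error $\eta/H$. Some listed pair has charge at most (11). In the original units, its expected profit is at least $P_0-2\eta$, and the items it sells have total expected surplus at most $W+1$. From now on, tariffs and capacities are those of this pair.

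Offer its menu to the buyer with untruncated values. Her choice can change only if $v_j>H$ for some sold item with positive capacity. On that event, the profit from the truncated buyer is at most the surplus of the other sold items, which is independent of $v_j$. The real profit is nonnegative. So the expected loss is at most the sum of the last terms in the charges.

We also sell the remainder $(X,1]$ of each item separately. Offer each linear piece of $\tilde c$ on this interval at a unit price attaining $\rho_j$, omitting pieces with $\rho_j=0$. Ties are broken toward buying. By additivity, these offers do not affect the choice from the first menu.

The first menu allocates at most $X$. By convexity, each extra piece therefore adds at most the integral of $\tilde c'$ over that piece to the cost. The extra expected profit is at least $T_j(X)$.

Since $c\le\tilde c$, the combined menu has $\mathrm{Rev}-\mathrm{Cost}$ at least $P_0-2\eta$ minus the total charge. By (10) and (11), this is at least
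$$E\pi-\sum_jF_j-O(C\eta)-o(1).$$
This proves (8). The algorithm performs this conversion on every listed pair, and Proposition 7 follows. ∎

## 5. Many bidders: proof of Theorem 1

Assume $1/\varepsilon\ge10$ is an integer. Discard the trivial case where all values are zero, and scale money so that $\max_{i,j,t}t\Pr[v_{ij}\ge t]=1$. Then $\mathrm{OPT}\ge1$.

Let $S$ be the total support size. Since $\sum_{ij}Ev_{ij}\le S$, any collection of menus, one per bidder, has total revenue at most $S$. Put
$$Q=2/\varepsilon^2,\qquad \delta=\varepsilon^2/(20n^2).$$

### 5.1 Border's constraints

For a random variable $Y\in[0,1]$ and $t\in[0,1]$, define
$$\Lambda_Y(t)=\max\{E[Y\phi]:0\le\phi\le1,\ E\phi\le t\}=\min_{y\in[0,1]}\big\{ty+E(Y-y)^+\big\}.$$
Both expressions give the contribution of the top $t$-fraction of $Y$ to its mean. This quantity is at most $t$, and it is monotone and convex in $Y$. It changes by at most $\delta$ when the law of $Y$ moves by $\delta$ in total variation.

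For $t\in[0,1]^n$, let $\Psi(t)=1-\prod_i(1-t_i)$. With $\sigma=\sum_it_i$, we have
$$\frac{\sigma}{1+\sigma}\le\Psi(t)\le\sigma,\qquad \Psi(\theta t)\ge\theta\Psi(t)\quad(0\le\theta\le1).\tag{12}$$

We use the following known result.

**Border's theorem** ([15]; asymmetric and algorithmic form in [1, Section 5.1]). Let bidders have independent finite types, and let $Y_i\in[0,1]$ be a function of bidder $i$'s type. The $Y_i$ are the interim winning probabilities of a single-item allocation rule if and only if
$$\sum_i\Lambda_{Y_i}(t_i)\le\Psi(t)\quad\text{for all }t\in[0,1]^n.$$
For explicitly listed type distributions, such a rule can be computed and run in polynomial time.

The usual statement uses indicator functions $\phi_i$, so these inequalities imply it. They are necessary because we may mark each bidder $i$ independently with probability $\phi_i$, and a marked bidder can win only if one exists.

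Let $\mathcal T=\{1,(1+\varepsilon)^{-1},\dots,t_0\}$, where $t_0$ is the first term that is at most $\varepsilon/n$. Let $\mathcal P$ consist of the vectors $\ell\in[0,1]^{[n]\times\mathcal T}$ such that, with $\ell_{i,0}=0$,
$$\sum_i\ell_{i,t_i}\le(1+\varepsilon)\Psi(t)\quad\text{for all }t\in(\mathcal T\cup\{0\})^n.$$
The slack in this inequality is a submodular function of $t$ on a product of chains. Such a function can be minimized in polynomial time, and so linear optimization over $\mathcal P$ takes polynomial time [16].

Let $M_i^*$ be bidder $i$'s interim menu in an optimal auction, with allocation $x_i^*$. Define
$$\ell^*_{ijt}=\min_{y\in\{0,1/Q,\dots,1\}}\big\{ty+E(x^*_{ij}-y)^+\big\}.\tag{13}$$

**Lemma 8.** $\ell^*\in\mathcal P^m$.

*Proof.* Rounding the unrestricted minimizer up, or taking $y=0$, gives $\ell^*_{ijt}\le\min\{\Lambda_{x^*_{ij}}(t)+t/Q,\ Ex^*_{ij}\}$. Hence, for each item $j$,
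$$\sum_i\ell^*_{ijt_i}\le\min\{\Psi(t)+\sigma/Q,\ 1\}.$$
If $\sigma\le1/\varepsilon$, then (12) gives $\sigma/Q\le\varepsilon\Psi(t)$. Otherwise it gives $1\le(1+\varepsilon)\Psi(t)$. ∎

### 5.2 Multipliers become tariffs

Let $d=nm|\mathcal T|$ and $G=S/\delta$, and take $\mu\in[0,G]^d$. For bidder $i$ and item $j$, list one tariff for every nonincreasing map $y:\mathcal T\to\{0,1/Q,\dots,1\}$:
$$F=\sum_t\mu_{ijt}\,t\,y_t,\qquad c(x)=\sum_t\mu_{ijt}(x-y_t)^+.$$
The map $y=0$ has $F=0$. There are at most $(|\mathcal T|+1)^Q$ tariffs. Since $|\mathcal T|=O(\varepsilon^{-1}\log(n/\varepsilon))$, this is at most $n$ times a function of $\varepsilon$.

Every menu for bidder $i$ has $\mathrm{Cost}\ge\sum_{j,t}\mu_{ijt}\Lambda_{x_{ij}}(t)$. The minimizers in (13) are nonincreasing in $t$, so $\mathrm{Cost}(M_i^*)\le\sum_{j,t}\mu_{ijt}\ell^*_{ijt}$.

Apply Proposition 7 to each bidder. The resulting lists contain menus $M_i$ with
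$$\sum_i\mathrm{Rev}(M_i)-\langle\mu,\Lambda\rangle\ge(1-2\varepsilon)\mathrm{OPT}-\langle\mu,\ell^*\rangle-n\delta,$$
where $\Lambda$ is the vector of all $\Lambda_{x_{ij}}(t)$.

For every listed menu, we estimate each $\Lambda_{x_{ij}}(t)$ within $\delta/(dG)$ from the empirical distribution of $x_{ij}$. We also estimate its revenue within $\delta$. To do so, sample conditionally on each possible value $s>0$ of $\max_jv_{ij}$, which is easy for a product distribution. The payment then lies in $[0,ms]$, and $s\Pr[\max_jv_{ij}=s]\le m$. So it suffices to estimate each conditional mean of $p/(ms)$ within $\delta/(m^2S)$.

Each estimate takes polynomially many samples. We take enough that all estimates in the algorithm are correct with probability at least $1-2^{-k}$, and assume this from now on.

For each bidder, pick the listed menu with the largest estimated value of revenue minus $\sum_{j,t}\mu_{ijt}\Lambda_{x_{ij}}(t)$. Let $\hat\Lambda\in[0,1]^d$ collect the estimates for the chosen menus. Let $\ell$ be a vertex of $\mathcal P^m$ maximizing $\langle\mu,\ell\rangle$, and put $g=\hat\Lambda-\ell\in[-1,1]^d$. By Lemma 8, the chosen menus satisfy
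$$\sum_i\mathrm{Rev}(M_i)-\langle\mu,g\rangle\ge(1-2\varepsilon)\mathrm{OPT}-4n\delta.\tag{14}$$

Now use online gradient ascent [17]. Start from $\mu^1=0$, and obtain $\mu^{r+1}$ by projecting $\mu^r+(\delta/d)g^r$ onto $[0,G]^d$. Run $R=(dG/\delta)^2$ rounds. Keeping the estimates on a fixed rational grid keeps all bit lengths polynomial. Telescoping $\|\mu^r-\mu\|^2$ gives
$$\frac1R\sum_r\langle\mu-\mu^r,g^r\rangle\le\delta\quad\text{for every }\mu\in[0,G]^d.$$

Let bars denote averages over the rounds. In particular, $(\bar x_i,\bar p_i)$ is the pointwise average of bidder $i$'s chosen rules. It is truthful and IR, and $\bar p_i\ge0$. By (14), for every $\mu\in[0,G]^d$,
$$\sum_iE\bar p_i-\langle\mu,\bar g\rangle\ge(1-3\varepsilon)\mathrm{OPT}\ge0.$$
Taking $\mu=0$ bounds the revenue. Taking $G$ times a unit vector shows that each coordinate of $\bar g$ is at most $S/G=\delta$. By convexity of $\Lambda_Y(t)$ in $Y$, we conclude that $\bar\ell\in\mathcal P^m$ satisfies
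$$\sum_iE\bar p_i\ge(1-3\varepsilon)\mathrm{OPT},\qquad \Lambda_{\bar x_{ij}}(t)\le\bar\ell_{ijt}+2\delta\quad(t\in\mathcal T).\tag{15}$$

### 5.3 Exact implementation

Put $\theta=(1+\varepsilon)^{-4}$. We implement the interim rules $(1-\varepsilon)\theta\,(\bar x_i,\bar p_i)$ exactly, one item at a time.

Fix an item $j$. Bidder $i$'s *label* is $\bar x_{ij}(v_i)$ rounded down to a multiple of $\delta$. By sampling, find a rational law, with full support on these multiples, within total variation $\delta$ of the label's law. Let $\hat Y_i$ have this law. By (15), $\Lambda_{\hat Y_i}(t)\le\bar\ell_{ijt}+3\delta$ for $t\in\mathcal T$.

We check that the variables $\theta\hat Y_i$ satisfy Border's condition. Split any $t\in[0,1]^n$ as $t'+t''$, where $t'$ holds the coordinates that are at least $t_0$.

* If $t'\ne0$, round its nonzero coordinates up to $\mathcal T$. By (12), they contribute at most $(1+\varepsilon)^2\Psi(t')+3n\delta$. This is at most $(1+\varepsilon)^3\Psi(t')$, since $3n\delta\le\varepsilon t_0\le\varepsilon\Psi(t')$.
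* The coordinates of $t''$ sum to at most $\varepsilon$. They contribute at most their sum, which is at most $(1+\varepsilon)\Psi(t'')$.

Moreover,
$$\Psi(t')+\Psi(t'')=\Psi(t)+\Psi(t')\Psi(t'')\le(1+\varepsilon)\Psi(t).$$
Thus $\theta\sum_i\Lambda_{\hat Y_i}(t_i)\le\Psi(t)$.

Border's theorem now gives a polynomial-time rule under which label $y$ wins with probability $\theta y$, when labels follow the estimated laws. Under the true laws, it wins with probability at least $\theta y-n\delta$.

Choose a *tentative winner* uniformly at random with probability $\varepsilon$, and by this rule otherwise. For a bidder $i$ reporting $v_i$, let $q$ be her interim probability of being the tentative winner, and let $z=(1-\varepsilon)\theta\,\bar x_{ij}(v_i)$. Then
$$q\ge z+\varepsilon/n-2n\delta\ge z+\varepsilon/(2n).$$
It remains to let the tentative winner keep the item with probability exactly $z/q$.

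We do not know $q$, but we can flip a coin of bias $q$ by simulating the other bidders afresh. We therefore use a Bernoulli factory, a tool brought to mechanism design in [18].

Huber [19] shows that, if $C>1$ and $Cp\le1-\zeta$, a coin of bias $Cp$ can be generated from at most $9.5C/\zeta$ expected flips of a coin of unknown bias $p$. Apply his algorithm with $p=(1-q)/2$, $C=2/(1-z)\le2/\varepsilon$ and $\zeta=\varepsilon/(2n)$. This gives a coin of bias $(1-q)/(1-z)$ in expected polynomial time.

Now repeat the following round, as in [20]. With probability $z$, stop and award the item. Otherwise flip the new coin, and on tails stop and withhold the item. Each round awards with probability $z$ and withholds with probability $q-z$. So the item is awarded with probability $z/q$, after $1/q\le2n/\varepsilon$ rounds in expectation.

Each item goes to at most one bidder, and bidder $i$'s interim allocation is exactly $(1-\varepsilon)\theta\,\bar x_i(v_i)$. As in [11], charge her the fraction
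$$\frac{\bar p_i(v_i)}{v_i\cdot\bar x_i(v_i)}\in[0,1]$$
of her reported value for the bundle she receives, with $0/0=0$. This is ex post IR, and her interim payment is exactly $(1-\varepsilon)\theta\,\bar p_i(v_i)$.

Her interim rule is a positive multiple of a truthful rule, so the auction is BIC. By (15), its revenue is at least
$$(1-\varepsilon)\theta(1-3\varepsilon)\mathrm{OPT}\ge(1-8\varepsilon)\mathrm{OPT}.$$
Every step is efficient. Replacing $\varepsilon$ by $\varepsilon/8$ proves Theorem 1. ∎

## References

1. S. Alaei, H. Fu, N. Haghpanah, J. Hartline, A. Malekian. Bayesian optimal auctions via multi- to single-agent reduction. EC 2012; arXiv:1203.5099.
2. Y. Cai, C. Daskalakis, S. M. Weinberg. An algorithmic characterization of multi-dimensional mechanisms. STOC 2012.
3. C. Daskalakis, A. Deckelbaum, C. Tzamos. The complexity of optimal mechanism design. SODA 2014.
4. B. Liu, Z. Liu, Z. Wang. Optimal multi-item auctions with i.i.d. values. arXiv:2610.11051.
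5. M. Babaioff, N. Immorlica, B. Lucier, S. M. Weinberg. A simple and approximately optimal mechanism for an additive buyer. FOCS 2014.
6. S. Hart, N. Nisan. Approximate revenue maximization with multiple items. EC 2012.
7. X. Li, A. C.-C. Yao. On revenue maximization for selling multiple independently distributed items. PNAS, 2013.
8. W. Ma, D. Simchi-Levi. Reaping the benefits of bundling under high production costs. AISTATS 2021. See also: A Bulow–Klemperer theorem for bundling and improved approximation bounds for simple auctions, arXiv:2610.24973.
9. A. C.-C. Yao. An n-to-1 bidder reduction for multi-item auctions and its applications. SODA 2015.
10. Y. Cai, N. Devanur, S. M. Weinberg. A duality based unified approach to Bayesian mechanism design. STOC 2016.
11. C. Daskalakis, S. M. Weinberg. Symmetries and optimal multi-dimensional mechanism design. EC 2012.
12. Y. Cai, Z. Huang. Simple and nearly optimal multi-item auctions. SODA 2013.
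13. M. Babaioff, Y. Gonczarowski, N. Nisan. The menu-size complexity of revenue approximation. STOC 2017.
14. P. Kothari, D. Mohan, A. Schvartzman, S. Singla, S. M. Weinberg. Approximation schemes for a unit-demand buyer with independent items via symmetries. FOCS 2019; arXiv:1905.05231.
15. K. Border. Implementation of reduced form auctions: a geometric approach. Econometrica, 1991.
16. M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*, Chapters 6 and 10. Springer, 1988.
17. M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. ICML 2003.
18. S. Dughmi, J. Hartline, R. Kleinberg, R. Niazadeh. Bernoulli factories and black-box reductions in mechanism design. STOC 2017.
19. M. Huber. Nearly optimal Bernoulli factories for linear functions. Combinatorics, Probability and Computing, 2016.
20. A. Lee, A. Doucet, K. Łatuszyński. Perfect simulation using atomic regeneration with application to sequential Monte Carlo. arXiv:1407.5770.
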